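# The Lopatinskii–Shapiro theorem for Hörmander vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the differential boundary problems that satisfy maximal estimates with respect to an arbitrary system of Hörmander vector fields, near a non-characteristic boundary point. The estimates hold if and only if an interior symbol and a boundary symbol are injective. The boundary symbol is an ordinary differential problem on the half-line, with coefficients in a unitary representation of a nilpotent group. The criterion gives sharp $L^p$ and Schauder estimates of all orders, hypoellipticity up to the boundary, and a Fredholm theorem.

## 1. Introduction and results

### 1.1 Previous work

An elliptic boundary problem is governed by its interior symbol and its boundary symbol [ADN, BdM]. Aastrup, Melo, Monthubert and Schrohe [AMMS] described the boundary part of Boutet de Monvel's algebra using the adiabatic groupoid of the boundary and its dilations. One of their stated aims was to extend the boundary calculus. Debord and Skandalis [DS] developed their construction into an approach to pseudodifferential calculus. This led Androulidakis, Mohsen and Yuncken [AMY] to a proof of the Helffer–Nourrigat conjecture [HN]: on a manifold *without boundary*, a polynomial in Hörmander vector fields is maximally hypoelliptic if and only if its representation-valued symbol is injective.

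With a boundary, the best results I know are the following.

- Kohn and Nirenberg [KN] proved smoothness up to a non-characteristic boundary for subelliptic quadratic forms.
- Jerison [Je] proved Schauder estimates for the Dirichlet problem on the Heisenberg group, and showed that they fail at characteristic points. Schauder estimates for second-order problems on other Carnot groups are in [BCC, BGM, CGS].
- For general Hörmander fields, Street developed function spaces and trace theorems [St1]. He also proved subelliptic estimates and heat kernel bounds for problems defined by a quadratic form that is *assumed* to satisfy a maximal estimate [St2, St3]. He notes in [St1] that there was not yet a definition of maximally subelliptic boundary problem generalizing the elliptic one.

We prove a necessary and sufficient symbol condition. It applies to systems of any order with general differential boundary conditions, and requires no positivity, variational structure or constant-rank hypothesis.

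### 1.2 Setting

Let $M$ be a manifold with boundary and a smooth positive density. Let $X_0,\dots,X_\nu$ be smooth real vector fields whose brackets of length at most $\kappa$ span $TM$. A boundary point is *non-characteristic* if some $X_i$ is transverse to $\partial M$ there. An operator has *order at most $k$* if it has the form $\sum_{|\alpha|\le k}a_\alpha X^\alpha$, where $\alpha$ runs over words and the $a_\alpha$ are smooth.

Let $\mathcal X$ be $L^p$ with $1<p<\infty$, or the Hölder space $C^{0,\sigma}$ with $0<\sigma<1$. Hölder norms use the Carnot–Carathéodory distance $d$ of a fixed extension of the fields across $\partial M$. Put
$$\|v\|_k=\sum_{|\alpha|\le k}\|X^\alpha v\|_{\mathcal X(M)},\qquad \|\beta\|_{k,\partial}=\inf\{\|v\|_k: v\text{ smooth},\ v|_{\partial M}=\beta\}.$$
See [St1] for the description of such trace spaces as Besov spaces.

Fix integer Douglis–Nirenberg weights $e_a\ge1$, $e'_b\ge0$ and $e''_c\ge1$. A *boundary problem* is a pair of matrices of operators $(P,B)$ with
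$$\operatorname{ord}P_{ba}\le e_a-e'_b,\qquad \operatorname{ord}B_{ca}\le e_a-e''_c .$$
The matrices may be rectangular, and $B$ may be empty. Write $\|u\|_{e}=\sum_a\|u_a\|_{e_a}$. The *maximal estimate at $x_0$* is
$$\|u\|_{e}\le C\big(\|Pu\|_{e'}+\|Bu\|_{e'',\partial}+\|u\|_0\big)\tag{E}$$
for all smooth $u$ supported in some neighbourhood of $x_0$ in $M$. The basic case is $P$ of order $m$ and $B_c$ of order $m_c<m$, with
$$e_a=m+s,\qquad e'_b=s,\qquad e''_c=m+s-m_c,\qquad s=0,1,2,\dots\tag{1.1}$$

### 1.3 The symbols

Let $x_0$ be a non-characteristic boundary point and $t$ a boundary defining function. After an invertible linear change of the fields with smooth coefficients, we have near $x_0$
$$X_0t=1,\qquad X_it=0\quad(i\ge1).$$
At an interior point $x_0$ we make the same normalization with a function $t>0$.

Let $\mathfrak g$ be the free nilpotent Lie algebra of step $\kappa$ on generators $Y_0,\dots,Y_\nu$, with dilations $\delta_r$. We identify it with its group $G$, and also regard its elements as left-invariant vector fields. Let $W\mapsto X_W$ be the linear map sending each bracket of the $Y_i$ of length at most $\kappa$ to the same bracket of the $X_i$. Let $t:G\to\mathbb R$ be the $Y_0$-coordinate. It is a homomorphism, with kernel $N=\exp\mathfrak n$. Put $G_+=\{t\ge0\}$.

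For $\xi\in T_x^*M$ and $r>0$, define $\xi^r\in\mathfrak g^*$ by $\xi^r(W)=\langle\xi,X_{\delta_rW}(x)\rangle$. Using sequences $x_n\to x_0$, $r_n\to0$ and $\xi_n\in T^*_{x_n}M$, define
$$\Gamma=\{\lim\xi_n^{r_n}:\ t(x_n)/r_n\to+\infty\}\subset\mathfrak g^*,$$
$$\Gamma_\partial=\{\lim(\xi_n^{r_n}|_{\mathfrak n}):\ x_n\in\partial M\}\subset\mathfrak n^* .$$
At an interior point, $\Gamma$ is the Helffer–Nourrigat cone and $\Gamma_\partial$ is empty.

Kirillov's correspondence assigns to $\lambda\in\mathfrak g^*$ or $\lambda\in\mathfrak n^*$ an irreducible unitary representation $\pi_\lambda$ of $G$ or $N$, with smooth vectors $\mathcal H_\lambda^\infty$. For $\lambda\in\mathfrak n^*$, the algebra $\mathfrak g$ acts on the Schwartz space $\mathcal S([0,\infty),\mathcal H^\infty_\lambda)$ by
$$\tilde\pi_\lambda(Y_0)=\partial_t,\qquad \tilde\pi_\lambda(W)=\pi_\lambda(e^{t\operatorname{ad}Y_0}W)\quad(W\in\mathfrak n).$$
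This is the action of the left-invariant fields on the functions $ne^{tY_0}\mapsto\pi_\lambda(n)v(t)$.

For $A=\sum_{|\alpha|\le k}a_\alpha X^\alpha$, put $A^\circ=\sum_{|\alpha|=k}a_\alpha(x_0)Y^\alpha$. Fix such an expression for each entry of $P$ and $B$, with $k$ prescribed by the weights. The two conditions are:

**(R)** For every $\lambda\in\Gamma\setminus\{0\}$, the operator $\pi_\lambda(P^\circ)$ is injective on smooth vectors.

**(LS)** For every $\lambda\in\Gamma_\partial\setminus\{0\}$, the map
$$v\longmapsto\big(\tilde\pi_\lambda(P^\circ)v,\ (\tilde\pi_\lambda(B^\circ)v)(0)\big)$$
is injective on Schwartz functions.

If the $X_i$ span $TM$, these are the classical interior and boundary symbols.

### 1.4 Results

**Theorem 1.** Let $x_0$ be a non-characteristic boundary point or an interior point. The following are equivalent.

- **(a)** (R) and (LS) hold at $x_0$.
- **(b)** (E) holds at $x_0$ in $L^p$ for some $p\in(1,\infty)$.
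- **(c)** (E) holds at $x_0$ in every $L^p$, $1<p<\infty$, and every $C^{0,\sigma}$, $0<\sigma<1$. The same is true after adding any integer $s\ge0$ to all the weights.

These conditions imply:

- **(d)** On any open set sufficiently close to $x_0$, every extendible distribution $u$ with $Pu$ smooth up to the boundary and $Bu|_{\partial M}$ smooth is itself smooth up to the boundary.

In particular, (a) does not depend on the choices made in §1.3.

For compact $M$, let $W^{k,p}$ and $W^{k,p}_\partial$ be the completions of the smooth functions in the $L^p$ norms $\|\cdot\|_k$ and $\|\cdot\|_{k,\partial}$.

**Theorem 2.** Let $M$ be compact with non-characteristic boundary, and consider
$$(P,B):W^{e,p}\to W^{e',p}\oplus W_\partial^{e'',p}.$$

1. This operator has finite-dimensional kernel and closed range if and only if (R) and (LS) hold at every point.
2. Suppose $P$ is square, the weights are (1.1), and all the symbols in (R) and (LS) are injective with dense range. Then the operator is Fredholm. Its kernel and the annihilator of its range consist of smooth functions, and they do not depend on $s$ or $p$.

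At interior points the $L^2$ form of Theorem 1 is due to [AMY]; our proof does not use it. The boundary statements are new. We do not treat characteristic points or vector fields with unequal weights, and we do not construct a pseudodifferential algebra or an index formula.

Following Simon's scaling method [Si], we reduce (E) to a Liouville theorem on tangent cones (§5). We prove that theorem by induction over central directions, an idea going back to [HN]. Each step of the induction uses (E) for a more overdetermined system (§6).

## 2. Tangent cones

The constructions here follow ideas of [RS, NSW, AMY, Mo]. We work in the extension of $M$. Set
$$\Phi_{x,r}(g)=\exp(X_{\delta_rg})(x),\qquad \mathfrak h_{x,r}=\{W:X_{\delta_rW}(x)=0\}\subset\mathfrak n .$$
Then $t(\Phi_{x,r}(g))=t(x)+r\,t(g)$, and $\mathfrak h_{x,r}$ has codimension $\dim M$ in $\mathfrak g$.

**Lemma 2.1.** Let $x$ be near $x_0$, let $g,h$ lie in a given compact set, and let $r$ be small.

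1. $\Phi_{x,r}$ is a submersion at $g$, and $\Phi_{x,r}(g)=x$ if and only if $g\in\mathfrak h_{x,r}$.
2. There are smooth maps $\mu_{x,r}$ with $\mu_{x,r}(g,0)=g$, $\mu_{x,r}(0,h)=h$ and
$$\Phi_{\Phi_{x,r}(g),r}(h)=\Phi_{x,r}(\mu_{x,r}(g,h)).$$
As $r\to0$, they converge to the group law in $C^\infty_{\rm loc}$, uniformly in $x$.

*Proof.* Write $\Phi_x=\Phi_{x,1}$. Choose a subspace $V\subset\mathfrak g$ mapped isomorphically onto $T_{x_0}M$. For small $g$, the map $V\ni v\mapsto\Phi_x(g+v)$ is a diffeomorphism on a ball of fixed radius. Write a small $g$ as $k+v$ with $X_k(x)=0$ and $v\in V$. Since $\Phi_x(k)=x$, we have $\Phi_x(g)=x$ exactly when $v=0$. This proves (1).

There is a unique small $v(x,g,h)\in V$, depending smoothly on its arguments, with $\Phi_x(gh+v)=\Phi_{\Phi_x(g)}(h)$. By the Baker–Campbell–Hausdorff formula, $v(x,\delta_rg,\delta_rh)$ is $r^{\kappa+1}$ times a smooth function. Take $\mu_{x,r}(g,h)=gh+\delta_r^{-1}v(x,\delta_rg,\delta_rh)$. ∎

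Now let $x_n\to x_0$ and $r_n\to0$, and abbreviate the subscript $(x_n,r_n)$ to $n$. Differentiating (2) at $h=0$ gives vector fields $Y_i^n\to Y_i$ on $G$ with
$$(r_nX_iv)\circ\Phi_n=Y_i^n(v\circ\Phi_n).\tag{2.1}$$
Also $\Phi_n(\mu_n(h,g))=\Phi_n(g)$ for $h\in\mathfrak h_n$.

**Lemma 2.2.** Suppose $\mathfrak h_n\to\mathfrak h$ in the Grassmannian.

1. $H=\exp\mathfrak h$ is a subgroup, and $\mathfrak h_{\Phi_n(g),r_n}\to g^{-1}\mathfrak hg$ for every $g$.
2. Every relatively compact open subset of $H\backslash G$ has, for large $n$, open embeddings $\Psi_n$ into the extension of $M$ such that $t\circ\Psi_n=t(x_n)+r_nt$ and $\Psi_n^*(r_nX_i)\to Y_i$ in $C^\infty$. After multiplication by constants, the pulled-back densities converge to the invariant density.

*Proof.* By Lemma 2.1, $\mu_n$ maps bounded subsets of $\mathfrak h_n\times\mathfrak h_n$ into $\mathfrak h_n$. So $H$ is a subgroup.

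Let $\varsigma$ be a smooth global section of $G\to H\backslash G$, and let $I_n:\mathfrak h\to\mathfrak h_n$ be linear isomorphisms tending to the identity. The maps $\Theta_n(h,z)=\mu_n(I_nh,\varsigma(z))$ converge to a diffeomorphism $H\times(H\backslash G)\to G$. So they are eventually embeddings on each compact set, and their inverses converge. Moreover $\Phi_n\Theta_n(h,z)=\Phi_n\varsigma(z)=:\Psi_n(z)$. Hence $\Psi_n$ is a local diffeomorphism, and the convergence of the fields follows from (2.1).

Suppose $\Phi_n(g')=\Phi_n(g)$ with $g,g'$ bounded. Solve $g'=\mu_n(h,g)$ with $h$ bounded. Cancelling the flow of $X_{\delta_{r_n}g}$ gives $\Phi_n(h)=x_n$, so $h\in\mathfrak h_n$. Together with the injectivity of $\Theta_n$, this proves that $\Psi_n$ is injective.

Apply the same observation to $g'=\mu_n(g,k)$ with $k\in\mathfrak h_{\Phi_n(g),r_n}$. Every limit of such $k$ then lies in $g^{-1}\mathfrak hg$, and equality of dimensions proves (1).

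Finally, the divergences of the fields $X_{\delta_{r_n}W}$ tend to zero. Their pull-backs converge to a spanning family of divergence-free fields. So the differentials of the logarithms of the Jacobians tend to zero. ∎

Let $\mathcal T$ be the set of limits $\mathfrak h$ obtained with $t(x_n)/r_n\to+\infty$, and $\mathcal T_\partial$ the set obtained with $t(x_n)=0$. Lemma 2.2(1) and diagonal sequences give three facts:

- $\mathcal T$ and $\mathcal T_\partial$ are compact, and are invariant under conjugation by $G$ and $N$ respectively.
- $\Gamma=\bigcup_{\mathcal T}\mathfrak h^\perp$ and $\Gamma_\partial=\bigcup_{\mathcal T_\partial}\mathfrak h^\perp$ are closed and coadjoint invariant. The annihilators are taken in $\mathfrak g^*$ and $\mathfrak n^*$ respectively.
- If $\mathfrak h\in\mathcal T_\partial$ and $t(g_n)\to+\infty$, every limit point of $g_n^{-1}\mathfrak hg_n$ lies in $\mathcal T$.

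A *model* is a triple $(\mathbb D,G',H)$ of one of two kinds:

- *interior:* $(G,G,H)$ with $\mathfrak h\in\mathcal T$;
- *boundary:* $(G_+,N,H)$ with $\mathfrak h\in\mathcal T_\partial$.

Put $\Omega=H\backslash\mathbb D$. Boundary conditions are always omitted on interior models. Write $[U]_k=\sum_{|\alpha|=k}\|Y^\alpha U\|_{L^p(\Omega)}$.

**Lemma 2.3.** If (E) holds in $L^p$, then on every model
$$[U]_e\le C\big([P^\circ U]_{e'}+[V]_{e''}\big)\tag{2.2}$$
for all compactly supported $U,V$, smooth up to the boundary, with $B^\circ U=V$ on $t=0$.

*Proof.* The rescaled operators $P^n,B^n$ in the charts $\Psi_n$ converge to $P^\circ,B^\circ$. Apply (E) to $u_a=r_n^{e_a}U_a\circ\Psi_n^{-1}$. Extend its boundary data by $r_n^{e''_c}(V+(B^n-B^\circ)U)_c\circ\Psi_n^{-1}$. Normalize the densities and let $n\to\infty$. The lower-order terms carry positive powers of $r_n$ and disappear. ∎

**Weights.** Let $|g|$ be the Carnot–Carathéodory norm on $G$ and $Q$ the homogeneous dimension. On $H\backslash G$, smooth the function $z\mapsto\inf\{|g|:Hg=z\}$ by right convolution with a nonnegative bump function of integral one, and call the result $\rho$. Its derivatives $Y^\alpha\rho$ with $|\alpha|\ge1$ are bounded, and its sublevel sets have polynomial volume growth. For fixed $L$ and $0<\epsilon\le1$, the weight $w_\epsilon=(1+\epsilon\rho)^{-L}$ satisfies
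$$|Y^\alpha w_\epsilon|\le C_\alpha\epsilon\,w_\epsilon\quad(|\alpha|\ge1),\qquad w_\epsilon(zg)\le C(1+|g|)^Lw_\epsilon(z).\tag{2.3}$$

## 3. Smoothness from an a priori estimate

This section uses tangential mollifiers as in [KN]. We work in a coordinate box or half-box $O$, with coordinates $(t,y)$ and $L^2$ norms.

Let $\mathsf c_{ba}$ be the coefficient of $X_0^{e_a-e'_b}$ in $P_{ba}$. Assume that the matrix $\mathsf c$ is injective at each point. Apply $\partial_t^{e'_b}$ to row $b$ of $Pu$, and then a left inverse of $\mathsf c$. This shows that $\mathbf u=(\partial_t^ju_a)_{j<e_a}$ satisfies
$$\partial_t\mathbf u=A(t,y,\partial_y)\mathbf u+\mathbf f,\tag{3.1}$$
where $\mathbf f$ is a combination of derivatives of $Pu$.

If $Pu$ is smooth, each use of (3.1) gains one derivative in $t$ and loses a fixed number in $y$. So an extendible distribution $u$ is smooth in $t$, up to the boundary, with values in distributions in $y$. In particular it has boundary values. This is the usual partial hypoellipticity [Hö2, Appendix B].

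**Lemma 3.1.** Let $Z$ be a vector field, possibly zero, with $Zt$ constant. Suppose that for $v\in C_c^\infty(O)$,
$$\|v\|_e\le C_0\big(\|Pv\|_{e'}+\|Bv\|_{e'',\partial}+\|v\|_{e-1}+\|Zv\|_{e-1}\big).\tag{3.2}$$
Let $u$ be an extendible distribution such that $PZ^ju$ and the boundary values of $BZ^ju$ are smooth for every $j\ge0$. Then $u$ is smooth. If these data all vanish, then on compact subsets of $O$,
$$|\partial^\alpha u|\le C\sum_{j\le J}\|Z^ju\|_{L^1(O)}.$$
The constants $C$ and $J$ are uniform when $C_0$ is fixed, the coefficients and a left inverse of $\mathsf c$ are bounded in $C^\infty$, and Hörmander's condition holds uniformly.

*Proof.* We first show that, for some $\delta\in(0,1]$ and all $v$ supported in a fixed compact subset of $O$,
$$\|\langle D_y\rangle^\delta v\|_{L^2}\le C\|v\|_1.\tag{3.3}$$
Away from the boundary this is Hörmander's estimate [Hö1], with some exponent $\delta_0$. At the boundary, integration along $X_0$ gives $\|v\|_{L^2(t<2\tau)}\le C\tau^{1/2}\|v\|_1$. Cut $v$ off at $t\approx\tau$ and apply the interior estimate to the remaining part. This gives
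$$\|v(t,y+h)-v(t,y)\|_{L^2}\le C(\tau^{1/2}+\tau^{-1}|h|^{\delta_0})\|v\|_1 .$$
Taking $\tau=|h|^{2\delta_0/3}$ proves (3.3) with $\delta=\delta_0/4$.

An *$s$-family* is a family of pseudodifferential operators in $y$, smooth in $t$, with three properties: each member is smoothing in $y$; the symbols and their $t$-derivatives are bounded in $S^s_{1,0}$; and the kernels have a common compact support in $O$. Commutation with $X_i$ or $Z$ preserves $s$-families. Commutation with a function lowers $s$ by one.

Write $u\in\mathcal K^s$ if $\|Tu\|_e$ is bounded as $T$ ranges over each $s$-family. By partial hypoellipticity, each $Tu$ is smooth. After shrinking $O$, we have $u\in\mathcal K^{s_0}$ for some $s_0$. For $Z\ne0$ we use the lemma only when all $Z^ju$ lie in $L^1(O)$, and we include this in its hypotheses. Then one $s_0$ works for all $Z^ju$.

We claim that $u,Zu\in\mathcal K^{s-\delta}$ implies $u\in\mathcal K^s$. A parametrix lets us write any $s$-family as $T=AT'+T''$, where $A$ is a fixed tangential operator of order $\delta$ and $T',T''$ are $(s-\delta)$-families. By (3.3) and commutation, $\|Av\|_{e-1}\le C\|v\|_e$. Hence $\|Tu\|_{e-1}$ and $\|TZu\|_{e-1}$ are bounded on $s$-families, and so is $\|ZTu\|_{e-1}$.

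If $R$ has order at most $k$, then
$$[R,T]=\sum_{|\alpha|<k}X^\alpha T_\alpha+\sum_{|\alpha|=k}X^\alpha T'_\alpha,$$
with $s$-families $T_\alpha$ and $(s-1)$-families $T'_\alpha$. So $\|PTu\|_{e'}$ and $\|BTu\|_{e'',\partial}$ are bounded too. Applying (3.2) to $Tu$ proves the claim.

Iterating over the functions $Z^ju$ gives $u\in\mathcal K^s$ for every $s$. Removing the mollifiers and using (3.1) gives smoothness. A bound for a given derivative uses finitely many steps, and each step is an inequality whose constants depend only on the stated data. ∎

## 4. Necessity: (b) implies (a)

Suppose $v\ne0$ lies in the kernel of the symbol at some $\lambda\ne0$. Choose a model with $\lambda|_{\mathfrak h}=0$.

Realize $\pi=\pi_\lambda$ by induction from a polarizing subgroup $K\subset G'$. Its smooth vectors are the Schwartz functions on $K\backslash G'$ [CG]. The inducing character is trivial on $K\cap H$. Therefore
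$$\omega(\varphi)=\int_{(K\cap H)\backslash H}\varphi(h)\,dh$$
is a nonzero continuous $H$-invariant functional on $\mathcal H_\lambda^\infty$; see [Fu]. In the interior and boundary cases respectively, define componentwise
$$U(g)=\omega(\pi(g)v),\qquad U(ne^{tY_0})=\omega(\pi(n)v(t)).$$
Then $U$ is a smooth solution of the homogeneous model problem on $\Omega$, and each $Y^\alpha U$ has polynomial growth. By irreducibility, $U\neq0$.

Let $k$ be the largest degree in which $\lambda$ is nonzero. The ideal $\mathfrak g_{>k}$ acts trivially. A suitable element $Z$ of degree $k$ in the Lie algebra of $G'$ satisfies $\pi(e^Z)=-1$, and it is central modulo $\mathfrak g_{>k}$. Thus each $F=Y^\alpha U_a$ satisfies $F(ze^Z)=-F(z)$.

Join the identity to $e^Z$ by a horizontal path. Precede this path by a long segment along $Y_0$, and follow it by the reverse segment. The new path stays in $G_+$ and has the same endpoint modulo $\exp\mathfrak g_{>k}$. Integrating along it and using (2.3) gives
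$$\|w_\epsilon F\|_{L^p}\le C\sum_i\|w_\epsilon Y_iF\|_{L^p}.$$
Choose the exponent of $w_\epsilon$ large enough that
$$\mathcal N=\sum_a\sum_{|\alpha|\le e_a}\|w_\epsilon Y^\alpha U_a\|_{L^p}$$
is finite. The preceding inequality bounds $\mathcal N$ by its top-order terms, uniformly in $\epsilon$.

Apply (2.2) to $w_\epsilon U$, with $V=[B^\circ,w_\epsilon]U$. Cutoffs $\chi(\rho/R)$ with $R\to\infty$ justify this. By (2.3), all commutator terms are $O(\epsilon\mathcal N)$. Hence $\mathcal N\le C\epsilon\mathcal N$, which is impossible for small $\epsilon$. ∎

## 5. A Liouville property implies the estimates

Assume that $\mathsf c(x_0)$ is injective. An *almost solution* on a model is a function $U$ on $\mathbb D$, integrable against some negative power of $1+|g|$, such that
$$P^\circ U,\qquad B^\circ U|_{t=0},\qquad U(h\,\cdot)-U\quad(h\in H)$$
are all polynomials. The boundary values exist in $\mathcal S'(N)$ by (3.1), whose coefficients are now polynomial.

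We say that $(P,B)$ has the *Liouville property* if every almost solution on every model is a polynomial. Raising all the weights does not change this property.

**Proposition 5.1.** The Liouville property implies (E) for every $\mathcal X$.

We will also use the following elementary fact.

**(P)** Let $\mathfrak a$ be a graded ideal, either contained in $\mathfrak n$ or equal to $\mathfrak g$. If $WU$ is a polynomial for every $W\in\mathfrak a$, then $U$ differs by a polynomial from a function killed by $\mathfrak a$.

Indeed, the left-invariant fields in $\mathfrak a$ and the constant fields in $\mathfrak a$ generate the same module over the polynomials. So the Poincaré lemma applies on the affine spaces $g+\mathfrak a$.

### 5.1 Littlewood–Paley facts

Identify a neighbourhood $O$ of $x_0$ with an open subset of a closed connected manifold $\tilde M$. Extend the fields, and add fields vanishing on $O$, so that Hörmander's condition holds on $\tilde M$. Let $\Delta=\sum X_i^*X_i$.

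Take a smooth dyadic spectral partition $1=\sum_{j\ge0}\Lambda_j$, with $\Lambda_j=\varphi(4^{-j}\Delta)$ for $j\ge1$. For $j\geq1$, write $\Lambda_j=4^{-j}\Delta\Lambda_j'$. Put
$$|v|_{j,K}=\sum_{|\alpha|\le K}2^{-j|\alpha|}|X^\alpha v|.$$
Let $\mathcal M$ be the Hardy–Littlewood maximal operator for $d$, and let $\mathcal M_qv=(\mathcal M|v|^q)^{1/q}$.

- For $\mathcal X=L^p$, set $\sigma=0$ and $\mathcal Y=L^p(\ell^2)$, and fix $1<q<\min(p,2)$.
- For $\mathcal X=C^{0,\sigma}$, set $\mathcal Y=L^\infty(\ell^\infty)$ and $q=2$.

We use three standard results.

1. The volume is doubling. For small $r$, the image under $\Phi_{x,r}$ of Haar measure on $\{|g|\le1\}$ is supported in $B(x,Cr)$ and has density at most $C/\operatorname{vol}B(x,r)$. This follows from [NSW, Theorems 1 and 7] and Fubini's theorem.

2. For $\varphi\in C_c^\infty(\mathbb R)$ and $r\le1$, the kernel of $(rX)^\alpha\varphi(r^2\Delta)(rX)^{\alpha'}$ is
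$$O\big(\operatorname{vol}B(x,r)^{-1}(1+d(x,y)/r)^{-L}\big)$$
for every $L$. This follows from the Gaussian bounds for the heat kernel and its derivatives [JS] and smooth functional calculus [KP].

3. We have $\|v\|_{0,\tilde M}\approx\|(2^{j\sigma}\Lambda_jv)_j\|_{\mathcal Y}$ [DOS, KP]. By the Fefferman–Stein inequality, $\mathcal M$ and $\mathcal M_q$ are bounded on $\mathcal Y$.

By (2) and doubling, there is a fixed $\gamma$ such that
$$|\Lambda_jv|_{j,K}(y)\le C_K(1+2^jd(x,y))^\gamma\,\mathcal M\Lambda_jv(x).\tag{5.1}$$
The same bound holds for $|\Lambda'_jv|_{j,K}(y)$. We also have
$$\|(2^{j(k+\sigma)}\Lambda_jv)_j\|_{\mathcal Y}\le C\|v\|_{k,\tilde M}\qquad(k\ge0),\tag{5.2}$$
$$\Big\|\sum_jv_j\Big\|_{k,\tilde M}\le C\|(2^{j(k+\sigma)}|v_j|_{j,k+2})_j\|_{\mathcal Y}\qquad(k\ge1).\tag{5.3}$$

To prove these, move derivatives onto the factor of coarser scale, writing the finer projection as $4^{-i}\Delta\Lambda_i'$ where necessary. This gives
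$$|\Lambda_iX^\alpha v_j|\le C2^{jk-|i-j|}\mathcal M|v_j|_{j,k+2}\qquad(|\alpha|\le k),$$
which with (3) proves (5.3). For even $k$, (5.2) follows from $|\Lambda_jv|\le C4^{-ja}\mathcal M\Lambda_j\Delta^av$, valid for $j\ge1$. For $k=2a-1$, write $\Delta^av=\sum_b X_b^*h_b$ with $h_b=X_b\Delta^{a-1}v$, and use in addition
$$|\Lambda_jX_b^*\Lambda_ih|\le C2^{j-|i-j|}\mathcal M\mathcal M\Lambda_ih.$$

Fix $0<\eta<1-1/q$. For a function $v$ of weight $k$, define
$$v_j^*=\sum_{i\ge0}2^{-\eta|i-j|}\,2^{i(k+\sigma)}\,\mathcal M_q\mathcal M\Lambda_iv .$$
For a vector, sum over the components with their respective weights. Then
$$\|(v_j^*)_j\|_{\mathcal Y}\le C\|v\|_{k,\tilde M}.\tag{5.4}$$

### 5.2 The blow-up lemma

Let $K_0$ be the largest weight plus $2$. Put $L_0=\kappa(K_0+1)+\gamma$, and fix an integer $K_1\ge\max(L_0,2K_0)$.

Choose $\phi\in C_c^\infty(G)$, supported in $\{t>1\}$, with integral one and vanishing moments of orders $1,\dots,K_1$. Define
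$$S_ju(x)=\int\phi(g)\,u(\Phi_{x,2^{-j}}(g))\,dg,\qquad D_j=S_j-S_{j-1}.$$
The operator $D_j$ has the same form, with kernel $\psi=\phi-2^{-Q}\phi\circ\delta_{1/2}$. This kernel is supported in $\{t>1\}$ and annihilates polynomials of degree at most $K_1$. At points with $t(x)\ge-2^{-j}$, both operators depend only on $u|_M$.

Call a triple $(u,f,\beta)$ on $\tilde M$ *admissible* if:

- it has finite norms for the weights $e,e',e''$;
- $u$ and $\beta$ are smooth on $O\cap\{t\ge0\}$;
- in $O$, we have $Pu=f$ for $t>0$ and $Bu=\beta$ at $t=0$.

**Lemma 5.2.** Assume the Liouville property. For each $\epsilon>0$ there are $C_\epsilon$, $j_\epsilon$ and a neighbourhood $O_\epsilon$ of $x_0$ such that
$$\sum_a2^{j(e_a+\sigma)}|D_ju_a|_{j,K_0}(x)\le\epsilon\,u_j^*(x)+C_\epsilon(f_j^*+\beta_j^*)(x)\tag{5.5}$$
for all admissible triples, all $j\ge j_\epsilon$, and all $x\in O_\epsilon$ with $t(x)\ge-2^{-j}$.

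*Proof.* Suppose not. Then there are triples $(u^n,f^n,\beta^n)$, points $x_n\to x_0$ and indices $j_n\to\infty$ for which the left side equals $1$, the quantity $(u^n)^*_{j_n}(x_n)$ is bounded, and the corresponding quantities for $f^n$ and $\beta^n$ tend to zero. Put $r_n=2^{-j_n}$. We pass to subsequences freely.

*Step 1: the model.* If $t(x_n)/r_n\to\infty$, let $x_n'=x_n$. Otherwise let $x'_n$ be the boundary point on the $X_0$-curve through $x_n$. Put $\Phi_n=\Phi_{x_n',r_n}$. We may assume that $x_n=\Phi_n(g_n)$ with $g_n\to g_\infty$ and $t(g_\infty)\ge-1$, and that $\mathfrak h_{x'_n,r_n}\to\mathfrak h$. This defines a model.

*Step 2: limits of dyadic families.* Write $i=j_n+l$ and $a_l=2^{\eta|l|-l(k+\sigma)}$. Say that a family $(v_{n,l})_{l\ge-j_n}$ has *type $k$* if, for every $K$,
$$|v_{n,l}|_{i,K}(y)\le C_Ka_l(1+2^id(x_n,y))^\gamma,\qquad \mathcal M_q|v_{n,l}|_{i,K}(x_n)\le C_Ka_l .$$
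Let $v^n$ be a component of $u^n$, $f^n$ or $\beta^n$, of weight $k$. By (5.1), the family $r_n^{-k-\sigma}\Lambda_{j_n+l}v^n$ has type $k$. For $f^n$ and $\beta^n$, its constants tend to zero. If $A$ has order at most $m$, then $r_n^mA$ sends type $k$ to type $k-m$.

Let $V_{n,l}=v_{n,l}\circ\Phi_n$ for a family of type $k\le K_0-2$. We record three facts.

(i) For fixed $l$, the functions $V_{n,l}$ are bounded in $C^\infty_{\rm loc}$, by (2.1). We may assume they converge to some $V_l$. Since $\Phi_n(\mu_n(h,g))=\Phi_n(g)$ for $h\in\mathfrak h_n$, the limit is left $H$-invariant. The corresponding limit for $r_n^mAv_{n,l}$ is $A^\circ V_l$.

(ii) Let $l<0$, and let $T$ denote the Taylor polynomial at $0$ of ordinary degree $K_0$. Apply Taylor's formula along $s\mapsto\Phi_n(sg)$, which is an integral curve of $X_{\delta_{r_n}g}$. Each derivative gains a factor $2^ir_n=2^l$, so
$$|(1-T)V_{n,l}(g)|\le C\,2^{l(K_0+1)}a_l\,(1+|g|)^{L_0}.$$
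These bounds are summable over $l<0$.

(iii) Let $l\ge0$. Result (1) of §5.1 gives
$$\|V_{n,l}\|_{L^q(|g|\le R)}\le Ca_lR^{Q/q}$$
for $R\ge1$ and $n\ge n(R)$. The same bound holds for $2^{-l}Y_0^nV_{n,l}$. Since $Y^n_0t=1$, the trace inequality bounds the local $L^q$ norm of $V_{n,l}$ on each slice $t=\text{const}$ by $C2^{l/q}a_l$. If $k\ge1$, these bounds are summable over $l\ge0$, because $\eta<1-1/q$.

Define
$$\Sigma_n=\sum_{l\ge0}V_{n,l}+\sum_{l<0}(1-T)V_{n,l},$$
and define $\Sigma$ by the same formula with the $V_l$. The function $\Sigma_n$ differs from $(\sum_lv_{n,l})\circ\Phi_n$ by a polynomial of degree at most $K_0$. If $k\ge1$, then $\Sigma_n\to\Sigma$ locally uniformly in $t$, as continuous functions of $t$ with values in $L^q_{\rm loc}(N)$.

For the families associated with $Pu^n$ and $f^n$, we may have $k=0$. For $l\ge0$, however, they are sums of terms $r_n^mAv_{n,l}$ with $v$ of type at least $1$. For $f^n$ this follows from $\Lambda_i=4^{-i}\Delta\Lambda'_i$. By (2.1) and integration by parts, we still have $\Sigma_n\to\Sigma$ as distributions.

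*Step 3: the limit is a polynomial.* Let $U$ be the limit $\Sigma$ for $u^n$, with pieces $U_l$. The limit for $Pu^n$ differs from $P^\circ U$ by $\sum_{l<0}(P^\circ T-TP^\circ)U_l$, which is a convergent series of polynomials of bounded degree. The limit for $f^n$ is zero. Since $Pu^n=f^n$ for $t>0$, it follows that $P^\circ U$ is a polynomial in the interior of $\mathbb D$.

The same argument on the slice $t=0$ shows that $B^\circ U|_{t=0}$ is a polynomial. Here we use $e''_c\ge1$. Each $U_l$ is $H$-invariant, so $U(h\,\cdot)-U$ is also a polynomial. Finally, (ii) and (iii) give $\int_{|g|\le R}|U|\le CR^{L_0+Q}$ for $R\ge1$.

Thus $U$ is an almost solution. By hypothesis it agrees on $\mathbb D$ with a polynomial, whose weighted degree is at most $L_0$.

*Step 4: the contradiction.* For $h$ near $g_\infty$, put
$$F_{n,l}(h)=(D_{j_n}u_{n,l})(\Phi_n(h))=\int\psi(g)\,U_{n,l}(\mu_n(h,g))\,dg .$$
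For fixed $l$, this converges in $C^\infty$ to $\int\psi(g)U_l(hg)\,dg$.

For $l\ge0$, a change of variables and (iii) give $\|F_{n,l}\|_{C^{K_0}}\le Ca_l$. For $l<0$, Taylor's formula centred at $\Phi_n(h)$ gives $\|F_{n,l}\|_{C^0}\le C2^{l(K_1+1)}a_l$, while $\|F_{n,l}\|_{C^{2K_0}}\le Ca_l$. Interpolation then gives $\|F_{n,l}\|_{C^{K_0}}\le C2^{lK_0}a_l$. All these bounds are summable.

Consequently $\sum_lF_{n,l}$ converges in $C^{K_0}$, near $g_\infty$, to $\int\psi(g)U(hg)\,dg$. The Taylor polynomials contribute nothing, because $\psi$ annihilates their left translates. On the support of $\psi$ we have $hg\in\mathbb D$, so the limit is zero by Step 3. Hence the left side of (5.5) tends to zero, although it equals $1$. ∎

### 5.3 Proof of Proposition 5.1

Let $u$ be smooth on $M$ and supported near $x_0$. Let $\mathcal N(u)<\infty$ be the infimum of $\|\tilde u\|_{e,\tilde M}$ over extensions of $u$ from $O\cap M$ to $\tilde M$.

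Choose a smooth $\chi$ that vanishes on $(-\infty,-1]$ and equals one on $[0,\infty)$. As in Rychkov's extension method [Ry], the function
$$\chi(2^Jt)S_Ju+\sum_{j>J}\chi(2^jt)D_ju$$
extends $u$, because the sum telescopes on $t\ge0$. Given $\epsilon$, take $J\ge j_\epsilon$ so large, and the support of $u$ so small, that every term is supported in $O_\epsilon$. The operator $S_J$ has a smooth kernel. So for any admissible triple $(\tilde u,f,\beta)$ with $\tilde u$ extending $u$, (5.3)–(5.5) give
$$\mathcal N(u)\le C_1\epsilon\|\tilde u\|_{e,\tilde M}+C'_\epsilon\big(\|f\|_{e',\tilde M}+\|\beta\|_{e'',\tilde M}+\|u\|_0\big).$$
The constant $C_1$ does not depend on $\epsilon$. Take $\epsilon=1/(2C_1)$ and minimize over $\tilde u$:
$$\mathcal N(u)\le C\big(\|f\|_{e',\tilde M}+\|\beta\|_{e'',\tilde M}+\|u\|_0\big).\tag{5.6}$$

It remains to extend the data with control of their norms. Functions of weight zero extend by zero in $L^p$, and by McShane's formula in $C^{0,\sigma}$. For weight $k\ge1$, apply (5.6) to the system $(X^\alpha)_{|\alpha|=k}$, with $e=k$, $e'=0$ and no boundary condition. This system has the Liouville property, by repeated use of (P). Hence every smooth $v$ supported near $x_0$ has an extension of norm at most $C\|v\|_k$.

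Apply this to $Pu$ and to a cut-off, nearly minimal extension of $Bu|_{\partial M}$. Then (5.6) gives (E). ∎

## 6. The Liouville theorem

**Proposition 6.1.** (R) and (LS) imply the Liouville property.

*Proof.* The functional $t$ belongs to $\Gamma$, and (R) at this functional says that $\mathsf c(x_0)$ is injective.

Choose a homogeneous basis $Z_1,\dots,Z_{k_0}$ of $\mathfrak g$, with nonincreasing degrees, such that $Z_{k_0}=Y_0$ and the other elements span $\mathfrak n$. Then $\mathfrak a_k=\operatorname{span}(Z_1,\dots,Z_k)$ is an ideal, and $Z_{k+1}$ is central modulo $\mathfrak a_k$.

Raise all the weights by $\kappa$. Let $P^{(k)}$ be $P$ with the additional rows $X_{Z_i}u_a$ for $i\le k$, of weights $e_a-\deg Z_i$. By (P), the problem $(P^{(k_0)},B)$ has the Liouville property.

Assume that $(P^{(k+1)},B)$ has it, and put $Z=Z_{k+1}$. We prove it for $(P^{(k)},B)$, first on all interior models and then on boundary models.

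*Step 1: reduction to a band of frequencies.* Let $U$ be an almost solution for $(P^{(k)},B)$. By (P), we may assume that $\mathfrak a_kU=0$.

Suppose first that the model is a boundary model and $Z=Y_0$. Then $U$ depends only on $t$, and
$$\partial_t^{e'_b}(P^\circ U)_b=\sum_a\mathsf c_{ba}(x_0)\,\partial_t^{e_a}U_a.$$
So $U$ is a polynomial.

In every other case $e^{sZ}\in G'$, and its left and right translations agree on $U$. Put $\theta*U=\int\theta(s)U(\,\cdot\,e^{sZ})\,ds$. If $\hat\theta\in C_c^\infty(\mathbb R\setminus\{0\})$, this convolution kills polynomials. Thus $\theta*U$ is exactly $H$-invariant and solves the homogeneous model problem for $(P^{(k)},B)$.

It suffices to show that all these functions vanish. If they do, the partial Fourier transform of $U$ along $Z$ is supported at zero, so $Z^JU=0$ for some $J$. Each $Z^jU$ is then a finite combination of translates of $U$ along $Z$, and hence is an almost solution. If $Z^{j+1}U$ is a polynomial, then $Z^jU$ is an almost solution for $(P^{(k+1)},B)$, so it is a polynomial. Descending on $j$ shows that $U$ is a polynomial.

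We therefore replace $U$ by $\theta*U$, assume $U\ne0$, and seek a contradiction. There are Schwartz functions $\theta_j$, with Fourier transforms vanishing near zero, such that
$$Z^jU=\theta_j*U\quad(j\ge0),\qquad U=\theta_{-1}*ZU.\tag{6.1}$$

*Step 2: uniform regularity.* By Proposition 5.1, $(P^{(k+1)},B)$ satisfies (E) in $L^2$. By Lemma 2.3, the model of $(P^{(k)},B)$ therefore satisfies (3.2) on all of $\Omega$, with this field $Z$.

At $z\in\Omega$, use the chart $v\mapsto ze^v$, where $v$ runs over the orthogonal complement of the stabilizer algebra of $z$, the basis $(Z_i)$ being orthonormal. The stabilizers lie in the compact set of subalgebras of $\mathfrak n$ of a fixed dimension. So $\Omega$ is covered by boxes and half-boxes of fixed sizes in which Lemma 3.1 applies uniformly.

Hence $U$ is smooth. Extend it by zero outside $\Omega$. Lemma 3.1 and (6.1) give, for every sufficiently large $L$,
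$$|Y^\alpha U(z)|\le C_{\alpha,L}\,U^\sharp_L(z),\qquad U^\sharp_L(z):=\int_G|U(zg)|(1+|g|)^{-L}dg .\tag{6.2}$$
Since $U_L^\sharp(zg)\le(1+|g|)^LU^\sharp_L(z)$, all derivatives of $U$ have polynomial growth with one common exponent.

Suppose a weight satisfies $w(zg)\le C_1(1+|g|)^{L_1}w(z)$. For $L>L_1+Q$, Minkowski's inequality gives
$$\|wU_L^\sharp\|_{L^2}\le C\|wU\|_{L^2}.\tag{6.3}$$
Fix the exponent of the weights $w_\epsilon$ so that $w_\epsilon U\in L^2$. Then
$$\|w_\epsilon Y^\alpha U\|_{L^2}\le C_\alpha\|w_\epsilon U\|_{L^2},\tag{6.4}$$
uniformly in $\epsilon$.

*Step 3: decay away from the boundary.* On a boundary model, we claim that for every large $L$,
$$|U(z)|/U^\sharp_L(z)\to0\quad\text{uniformly as }t(z)\to\infty.\tag{6.5}$$
Otherwise choose $z_n$ with $t(z_n)\to\infty$ at which the ratio is bounded below. By (6.2), a subsequence of the functions $g\mapsto U(z_ng)/U_L^\sharp(z_n)$ converges in $C^\infty_{\rm loc}(G)$. The limit is nonzero, has polynomial growth, and is killed by $(P^{(k)})^\circ$.

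By §2, the stabilizers of the $z_n$ subconverge to an element of $\mathcal T$. So the limit is a solution on an interior model, and hence a polynomial. But it is fixed by convolution with $\theta_0$, which kills polynomials. This proves (6.5).

Apply (6.3) with $w=\min(1+|t|,R)^jw_\epsilon$, for which $C_1$ and $L_1$ do not depend on $R$ or $\epsilon$. By (6.5), there is $T_j$ such that $\|wU\|_{L^2(t>T_j)}\le\frac12\|wU\|_{L^2}$. Absorb this term, let $R\to\infty$, and use (6.2) and (6.3) again. We obtain
$$\|(1+t)^jw_\epsilon Y^\alpha U\|_{L^2}\le C_{j,\alpha}\|w_\epsilon U\|_{L^2}.\tag{6.6}$$

*Step 4: a null vector in a unitary representation.* Put $V_\epsilon=w_\epsilon U/\|w_\epsilon U\|_{L^2}$. By (2.3), (6.1), (6.4) and (6.6), the following hold as $\epsilon\to0$.

- Every derivative of $V_\epsilon$ is bounded in $L^2(\Omega)$. On a boundary model, this remains true after multiplication by any power of $t$.
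- $P^\circ V_\epsilon$ and $B^\circ V_\epsilon|_{t=0}$ tend to zero in $L^2$.
- $\|ZV_\epsilon\|_{L^2}$ is bounded below by a positive constant.

Define $F_\epsilon:\mathbb D\to L^2(H\backslash G')$ componentwise by $F_\epsilon(g)(z)=V_\epsilon(zg)$. These functions are equivariant for the quasi-regular representation of $G'$. Their derivatives are locally bounded, uniformly in $\epsilon$. On a boundary model this uses the Sobolev inequality in $t$, which also gives uniform rapid decay along $e^{tY_0}$.

Take a Hilbert space ultraproduct along a sequence $\epsilon\to0$. The uniform bounds on derivatives give a smooth limit function $F$ on $\mathbb D$ with
$$P^\circ F=0,\qquad B^\circ F|_{t=0}=0,\qquad ZF\ne0 .$$
The components of its values span a separable Hilbert space. On that space $G'$ acts by a continuous unitary representation $\Pi$, and $F(g'g)=\Pi(g')F(g)$. The matrix coefficients of the spanning vectors are locally uniform limits of matrix coefficients of $L^2(H\backslash G')$. So $\Pi$ is weakly contained in that representation.

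The irreducible representations weakly contained in $L^2(H\backslash G')$ are the $\pi_\lambda$ with $\lambda\in\overline{\operatorname{Ad}^*(G')\mathfrak h^\perp}$. This follows from the decomposition of the quasi-regular representation [CGG] and the fact that Kirillov's correspondence is a homeomorphism [Br]. By §2, this closure lies in $\Gamma$ for an interior model and in $\Gamma_\partial$ for a boundary model.

Decompose $\Pi$ as a direct integral of irreducibles. Almost all of them are weakly contained in $\Pi$. Let $v$ be the value of $F$ at the identity on an interior model, and let $v(t)=F(e^{tY_0})$ on a boundary model. Then $v$ is a smooth vector, respectively a Schwartz function with values in smooth vectors.

These properties are expressed by countably many Hilbert norms, and each norm decomposes under the direct integral. So almost every component of $v$ has the same property and lies in the kernel of the corresponding symbol. By (R) or (LS), almost every component in a nontrivial representation vanishes. Thus $F$ is $G'$-invariant, and $ZF=0$. This contradiction completes the induction. ∎

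**Proof of Theorem 1.** Propositions 6.1 and 5.1 give (a) ⇒ (c). The implication (c) ⇒ (b) is trivial, and §4 gives (b) ⇒ (a). Statement (d) is Lemma 3.1 with $Z=0$. ∎

## 7. Proof of Theorem 2

**Part 1.** The inclusion $W^{1,p}\subset L^p$ is compact. This follows from the extension bound in §5.3, from (5.2), and from the fact that each $\Lambda_j$ has finite rank. Hence $W^{k,p}\subset W^{k-1,p}$ is compact.

If (R) and (LS) hold everywhere, a partition of unity gives the global estimate with the compact error term $\|u\|_{e-1}$. So the kernel is finite-dimensional and the range is closed. Conversely, these two properties imply the global form of (E), and Theorem 1 applies.

**Part 2.** First take $s=0$ and $p=2$. An annihilator of the range is a pair $v\in L^2(M)$, $w\in\mathcal D'(\partial M)$ with
$$\langle Pu,v\rangle+\langle Bu,w\rangle_{\partial M}=0\quad\text{for all smooth }u.$$
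Then $P^*v=0$ in the interior, and $v$ has boundary values by §3.

Locally, move all factors $X_0$ to the right, and write $B_c=\sum_{i<m}b_{ci}X_0^i$. Here $b_{ci}$ has order at most $m_c-i$ and is a polynomial in the tangential fields $(\operatorname{ad}X_0)^kX_j$, $j\ge1$. Integration by parts gives Green's formula
$$\langle Pu,v\rangle-\langle u,P^*v\rangle=\sum_{i<m}\langle X_0^iu,E_iv\rangle_{\partial M},\qquad\operatorname{ord}E_i\le m-1-i .$$
The Cauchy data of $u$ are arbitrary. Therefore
$$E_iv+\sum_cb_{ci}^*w_c=0\quad\text{on }\partial M\qquad(i<m).\tag{7.1}$$

Consider first the Dirichlet problem for $\mathcal L=1+\sum X_i^*X_i$. Its symbols are injective, by the integration by parts in §8. For this problem, (7.1) gives $v|_{\partial M}=0$. So $v$ is smooth by Theorem 1(d), whence $v=0$ and then $w=0$. By Part 1 and Theorem 1(d), the Dirichlet problem is an isomorphism $C^\infty(M)\to C^\infty(M)\oplus C^\infty(\partial M)$.

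It follows that every $w\in\mathcal D'(\partial M)$ is the boundary value of an extendible distribution $h$ with $\mathcal Lh=0$. Indeed, let $\partial_{\rm n}$ be the inward conormal derivative. By transposition there are $h\in C^\infty(M)'$ and $w'\in\mathcal D'(\partial M)$ with
$$\langle\mathcal Lu,h\rangle+\langle u,w'\rangle_{\partial M}=\langle\partial_{\rm n}u,w\rangle_{\partial M}.$$
So $\mathcal Lh=0$ in the interior. Also $h$ is the extension by zero of its interior part, since an additional term supported on $\partial M$ would produce normal derivatives of $u$ of order at least two. Green's formula now gives $h|_{\partial M}=w$.

Return to the general problem, and extend each $w_c$ to such an $h_c$. The pair $(v,h)$ solves
$$P^*v=0,\qquad\mathcal Lh_c=0,\qquad\Big(E_iv+\sum_cb_{ci}^*h_c\Big)\Big|_{\partial M}=0 .$$
This is a boundary problem in the sense of §1.2. The unknowns have weights $m+1$ and $m_c+2$, the interior rows have weights $1$ and $m_c$, and boundary row $i$ has weight $i+2$.

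It satisfies (R), because $\pi_\lambda(P^\circ)$ has dense range. For (LS), note that the same commutations and integrations by parts hold for $\tilde\pi_\lambda$, with all operators replaced by their models. So if $(v,h)$ is in the kernel of the boundary symbol, then $(v,h(0))$ annihilates the range of the boundary symbol of $(P,B)$. Density gives $v=0$ and $h(0)=0$. Dirichlet uniqueness then gives $h=0$.

By Theorem 1(d), every annihilator $(v,w)$ is smooth. The annihilators form a Banach space, which is finite-dimensional by the closed graph theorem and the Arzelà–Ascoli theorem.

Smooth data orthogonal to this space have a solution in $W^{m,2}$, and that solution is smooth. For any $s$ and $p$, the range is closed by Part 1. It is contained in the space of data orthogonal to the same smooth annihilators, and it contains the smooth elements of that space, which are dense in it. So the two spaces coincide. The kernel is smooth by Theorem 1(d). ∎

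## 8. Applications

**Sums of squares.** Let $P=-\sum a_{ij}X_iX_j$ plus terms of order at most one, with $(a_{ij})$ real, symmetric and positive definite. Let $B=1$, or let $B=\sum b_iX_i+b$ with $\sum b_iX_i$ real and transverse to $\partial M$.

For $v$ in the kernel of the boundary symbol, integration by parts gives
$$0=\int_0^\infty\sum_{i,j}a_{ij}\langle\tilde\pi(Y_j)v,\tilde\pi(Y_i)v\rangle\,dt+\sum_ja_{0j}\langle(\tilde\pi(Y_j)v)(0),v(0)\rangle .$$
The operators $\pi(Y_j)$ with $j\ge1$ are skew-symmetric. So either boundary condition makes the last sum purely imaginary. Hence $v'=0$, and $v=0$. Condition (R) follows in the same way. We conclude:

> For every Hörmander system, the Dirichlet, Neumann and real oblique derivative problems satisfy sharp $L^p$ and Schauder estimates of all orders at non-characteristic boundary points.

**A spectral threshold.** On the Heisenberg half-space $t\ge0$, take $X_0=\partial_t$, $X_1=\partial_y+t\partial_z$ and
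$$P_\alpha=-X_0^2-X_1^2+i\alpha[X_0,X_1],\qquad\alpha\in\mathbb C .$$
Condition (R) says that $\alpha$ is not an odd integer. The boundary symbol of $P_\alpha$ is
$$-\partial_t^2+(\eta+t\zeta)^2-\alpha\zeta,\qquad(\eta,\zeta)\ne0.$$
As $\eta$ varies, the Neumann eigenvalues of $-\partial_t^2+(t+\eta)^2$ on the half-line fill the interval $[\Theta_0,\infty)$, where $\Theta_0\approx0.59$ is the de Gennes constant [FH]. Hence the Neumann problem for $P_\alpha$ satisfies the maximal estimates if and only if
$$\alpha\notin(-\infty,-\Theta_0]\cup[\Theta_0,\infty).$$

**The one-sided cone is necessary.** Take the same $P_\alpha$ with the Grushin fields $X_0=\partial_t$ and $X_1=t\partial_y$, on $t\ge0$. Now $\Gamma$ contains only characters, so (R) always holds, and $\Gamma_\partial=\{\eta=0\}$. The Dirichlet problem satisfies the maximal estimates exactly when $\alpha\notin\pm\{3,7,11,\dots\}$. This includes $\alpha=1$, for which $P_\alpha$ is not hypoelliptic on the whole plane. So the two-sided Helffer–Nourrigat cone cannot replace $\Gamma$ in Theorem 1.

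## References

- [AMMS] J. Aastrup, S. T. Melo, B. Monthubert, E. Schrohe, *Boutet de Monvel's calculus and groupoids I*, arXiv:math/0611336.
- [ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, II*, Comm. Pure Appl. Math. 12 (1959), 17 (1964).
- [AMY] I. Androulidakis, O. Mohsen, R. Yuncken, *A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer–Nourrigat conjecture*, arXiv:2201.12060.
- [BCC] A. Baldi, G. Citti, G. Cupini, *Schauder estimates at the boundary for sub-laplacians in Carnot groups*, arXiv:1610.03270.
- [BGM] A. Banerjee, N. Garofalo, I. Munive, *Higher order boundary Schauder estimates in Carnot groups*, arXiv:2210.12950.
- [BdM] L. Boutet de Monvel, *Boundary problems for pseudo-differential operators*, Acta Math. 126 (1971).
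- [Br] I. Brown, *Dual topology of a nilpotent Lie group*, Ann. Sci. École Norm. Sup. 6 (1973).
- [CGS] G. Citti, G. Giovannardi, Y. Sire, *Schauder estimates up to the boundary on H-type groups: an approach via the double layer potential*, arXiv:2104.08115.
- [CG] L. Corwin, F. Greenleaf, *Representations of Nilpotent Lie Groups and Their Applications*, Cambridge, 1990.
- [CGG] L. Corwin, F. Greenleaf, G. Grélaud, *Direct integral decompositions and multiplicities for induced representations of nilpotent Lie groups*, Trans. Amer. Math. Soc. 304 (1987).
- [DS] C. Debord, G. Skandalis, *Adiabatic groupoid, crossed product by $\mathbb R_+^*$ and pseudodifferential calculus*, arXiv:1307.6320; *Blowup constructions for Lie groupoids and a Boutet de Monvel type calculus*, arXiv:1705.09588.
- [DOS] X. T. Duong, E. M. Ouhabaz, A. Sikora, *Plancherel-type estimates and sharp spectral multipliers*, J. Funct. Anal. 196 (2002).
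- [FH] S. Fournais, B. Helffer, *Spectral Methods in Surface Superconductivity*, Birkhäuser, 2010.
- [Fu] H. Fujiwara, *Représentations monomiales des groupes de Lie nilpotents*, Pacific J. Math. 127 (1987).
- [HN] B. Helffer, J. Nourrigat, *Hypoellipticité maximale pour des opérateurs polynômes de champs de vecteurs*, Birkhäuser, 1985.
- [Hö1] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).
- [Hö2] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
- [Je] D. Jerison, *The Dirichlet problem for the Kohn Laplacian on the Heisenberg group I, II*, J. Funct. Anal. 43 (1981).
- [JS] D. Jerison, A. Sánchez-Calle, *Estimates for the heat kernel for a sum of squares of vector fields*, Indiana Univ. Math. J. 35 (1986).
- [KP] G. Kerkyacharian, P. Petrushev, *Heat kernel based decomposition of spaces of distributions in the framework of Dirichlet spaces*, Trans. Amer. Math. Soc. 367 (2015).
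- [KN] J. J. Kohn, L. Nirenberg, *Non-coercive boundary value problems*, Comm. Pure Appl. Math. 18 (1965).
- [Mo] O. Mohsen, *Tangent groupoid and tangent cones in sub-Riemannian geometry*, 2022.
- [NSW] A. Nagel, E. M. Stein, S. Wainger, *Balls and metrics defined by vector fields I*, Acta Math. 155 (1985).
- [RS] L. Rothschild, E. M. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976).
- [Ry] V. Rychkov, *On restrictions and extensions of the Besov and Triebel–Lizorkin spaces with respect to Lipschitz domains*, J. London Math. Soc. 60 (1999).
- [Si] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).
- [St1] B. Street, *Function spaces and trace theorems for maximally subelliptic boundary value problems*, arXiv:2510.12775.
- [St2] B. Street, *A priori estimates for maximally subelliptic quadratic forms*, arXiv:2602.02441.
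- [St3] B. Street, *Higher-order Gaussian bounds for maximally subelliptic boundary value problems*, arXiv:2609.00245.
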